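# A geometric characterization of Hardy's inequality on arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which open sets $\Omega\subsetneq\mathbb R^n$ admit the $L^p$ Hardy inequality, $1<p<\infty$. The inequality holds if and only if no weak tangent $F$ of the complement satisfies $\dim_H F\le n-p\le\dim_A F$. Equivalently, it holds if and only if the volumes of the boundary layers of $\Omega$ satisfy one explicit inequality in every ball. No capacities occur, and no regularity of $\Omega$ is assumed. We also characterize the open sets admitting the full, regional and localized fractional Hardy inequalities, for all $0<p<\infty$. The volume criterion is proved in doubling metric measure spaces. As an application, every proper semialgebraic open set admits the $L^p$ Hardy inequality for every non-integer $p>1$.

## 1. Introduction

Let $\emptyset\ne\Omega\subsetneq\mathbb R^n$ be open, and put $E=\mathbb R^n\setminus\Omega$ and $\delta=\operatorname{dist}(\cdot,E)$. We ask for which $\Omega$ the Hardy inequality

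$$\int_\Omega\frac{|u|^p}{\delta^p}\,dx\le C\int_\Omega|\nabla u|^p\,dx\tag{$H_p$}$$

holds for all $u\in C_c^\infty(\Omega)$. We ask the same about the fractional inequality

$$\int_\Omega\frac{|u|^p}{\delta^{sp}}\,dx\le C\int_Y\int_Y\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dy\,dx,\tag{1.1}$$

which is called *full* if $Y=\mathbb R^n$ and *regional* if $Y=\Omega$.

### Previous results

For $p>n$, $(H_p)$ always holds. For $p=n$, it holds exactly when $E$ is unbounded and uniformly perfect (Ancona [2], Lewis [18]; see [14]). For $1<p<n$, and for (1.1), the following was known.

*Sufficient conditions.* $(H_p)$ holds if $E$ is uniformly $p$-fat (Ancona [2], Lewis [18], Wannebo [22]). It also holds if $E$ is thin, meaning that its Assouad dimension satisfies $\dim_AE<n-p$ (Aikawa [1], Koskela and Zhong [15], Lehrbäck [16]). Lehrbäck [16] also treats weights, metric spaces, and the union of a fat set with a thin set.

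Dyda and Vähäkangas [7], building on [6], proved the regional inequality for plump sets whose boundary is uniformly fat or uniformly thin. They asked what must be added to fatness in general. Ihnatsyeva, Lehrbäck, Tuominen and Vähäkangas [13] gave a sufficient visibility condition. None of these conditions is necessary.

*Necessary conditions.* Koskela and Zhong [15] showed that $(H_p)$ forces a dichotomy: for each ball $B$, either $\dim_H(E\cap2B)>n-p$ or $\dim_A(E\cap B)<n-p$. This is not sufficient.

*Analytic criteria.* The inequalities are equivalent to capacity estimates for all compact subsets of $\Omega$ (Maz'ya [21]; see [8] for (1.1)). Related criteria use quasiadditivity of capacity [17, 8] or strong barriers [2]. The recent papers [4, 5, 12] prove Hardy inequalities on all open sets after replacing $\delta$ by a quantity defined through capacities.

To my knowledge, no necessary and sufficient condition in terms of the metric geometry of a general open set was known, either for $(H_p)$ with $1<p<n$ or for (1.1) with $sp<n$.

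### New results

For $\alpha>0$ consider the following condition: there is a constant $A$ such that for all $x\in E$ and $0<r\le R$,

$$\int_{B(x,R)\cap\{\delta\ge r\}}\frac{dy}{\delta(y)^\alpha}\le A\left(R^{n-\alpha}+\frac{|B(x,2R)\cap\{\delta<r\}|}{r^\alpha}\right).\tag{$V_\alpha$}$$

It says that the intermediate boundary layers are controlled by the outermost and innermost ones together.

A closed set $F$ is a *weak tangent* of $E$ if there are $x_i\in E$ and $r_i>0$ such that $\operatorname{dist}(\cdot,(E-x_i)/r_i)\to\operatorname{dist}(\cdot,F)$ locally uniformly. The $r_i$ are unrestricted. Thus blow-ups, blow-downs and translates of $E$ all count.

Let $N(S,t)$ be the least number of sets of diameter at most $t$ needed to cover $S$. The Assouad dimension $\dim_AF$ is the infimum of those $\lambda$ for which $N(F\cap B(x,R),r)\le C(R/r)^\lambda$ for all $x\in F$ and all $0<r<R<\infty$. Define

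$$\Sigma(E)=\bigcup_{F\text{ a weak tangent of }E}[\dim_HF,\ \dim_AF].$$

**Theorem A.** *Let $\emptyset\ne\Omega\subsetneq\mathbb R^n$ be open and $1<p<\infty$. Then*

$$(H_p)\iff(V_p)\iff n-p\notin\Sigma(E).$$

*More generally, let $1\le p<\infty$ and $\beta<p-1$. The inequality $\int_\Omega|u|^p\delta^{\beta-p}\le C\int_\Omega|\nabla u|^p\delta^\beta$ holds on $C_c^\infty(\Omega)$ if and only if $(V_{p-\beta})$ holds, and if and only if $n-p+\beta\notin\Sigma(E)$.*

So a dichotomy of Koskela–Zhong type becomes sufficient once it is imposed on all weak tangents.

**Theorem B.** *Let $\emptyset\ne\Omega\subsetneq\mathbb R^n$ be open, $0<s<1$, $0<p<\infty$ and $\alpha=sp$.*

1. *The full inequality (1.1) holds if and only if $(V_\alpha)$ holds, and if and only if $n-\alpha\notin\Sigma(E)$.*
2. *The regional inequality (1.1) holds if and only if there is $A$ such that for all $x\in E$ and $0<r\le R$,*
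$$\int_{B(x,R)\cap\{\delta\ge r\}}\frac{dy}{\delta^\alpha}\le A\left(\frac{|\Omega\cap B(x,2R)|}{R^\alpha}+\frac{|\Omega\cap B(x,2R)\cap\{\delta<r\}|}{r^\alpha}\right).$$
3. *If $\alpha>1$, both inequalities are equivalent to $(H_\alpha)$.*

*In each case validity depends only on the product $sp$, and the admissible products form an open set.*

Theorem 2.1 below also characterizes the localized inequality with a general scale function $\phi$, which is the subject of [7]. Openness was known for the full inequality when $\Omega$ is bounded and $p>1$ (Eriksson-Bique and Kline [9]). The equivalence of the full and regional inequalities for $sp>1$ can also be deduced from Loss and Sloane [20].

**Corollary C.** *Let $\emptyset\neq\Omega\subsetneq\mathbb R^n$ be a semialgebraic open set, possibly unbounded and with arbitrary singularities. Then $(H_p)$ holds for every non-integer $p>1$, and the full inequality (1.1) holds whenever $sp$ is not an integer. For an integer $p>1$, $(H_p)$ fails exactly when some weak tangent of $E$ has dimension $n-p$.*

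**Corollary D.** *Let $E_1\subsetneq\mathbb R^{n_1}$ and $E_2\subsetneq\mathbb R^{n_2}$ be nonempty closed sets that are bi-Lipschitz equivalent as metric spaces. If $p_1,p_2>1$ and $n_1-p_1=n_2-p_2$, then $\mathbb R^{n_1}\setminus E_1$ satisfies $(H_{p_1})$ if and only if $\mathbb R^{n_2}\setminus E_2$ satisfies $(H_{p_2})$.*

An open set $\Omega$ is *plump* if there is $\kappa\in(0,1)$ such that for all $x\in\overline\Omega$ and $0<t<\operatorname{diam}\Omega$, some $z\in\overline B(x,t)$ satisfies $B(z,\kappa t)\subset\Omega$. The sufficient conditions of [7] for (1.1) can be replaced by an exact one.

**Corollary E.** *Let $\Omega$ be plump, $0<s<1$ and $0<sp<n$. If $\Omega$ is unbounded, the regional inequality holds if and only if $n-sp\notin\Sigma(\partial\Omega)$. If $\Omega$ is bounded, it holds if and only if $n-sp\notin\Sigma(\partial\Omega)$ and $\dim_H\partial\Omega>n-sp$.*

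**Examples.** The solid tube $\mathbb R^k\times\overline B^{\,n-k}$ has $\Sigma=\{k,n\}$. The set $\mathbb R^l\times\mathbb Z^k\times\{0\}$ has $\Sigma=[l,l+k]$.

Next let $I=\mathbb N\setminus\bigcup_k(2^k,2^k+k]$ and $E=\{\sum_{j\in I}\epsilon_j2^{-j}:\epsilon_j\in\{0,1\}\}^n$. This set has Hausdorff dimension $n$ in every ball centred on it. However, $\{0,1,2,\dots\}^n$ is a weak tangent, so $(H_p)$ fails for all $1<p\le n$.

### Method and scope

The main step is to construct a Markov kernel that moves each point $x$ a distance of order $\delta(x)$ and strictly contracts the measure $\delta^{-\alpha}dx$. The Hardy inequality then follows by absorption, as in [6, 7]. In [7] all mass moves in one direction, either towards the boundary or away from it. Here the direction depends on the point, and $(V_\alpha)$ guarantees that one of the two directions always works.

To pass to gradients we use Wannebo's perturbation of the weight [22], as in [16]. The critical weak tangent is found by zooming in at a random point and scale, an idea going back to Furstenberg [10].

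We do not treat gradient inequalities with $\beta\ge p-1$, and we do not optimize constants.

## 2. The general theorem

Let $(X,\rho)$ be a metric space with a Borel measure $\mu$, and let $\phi:(0,\infty)\to(0,\infty)$ be a Borel function. Assume that for some $C_0\ge1$, $Q>0$ and $0<a\le b$,

$$0<\mu(B(x,\lambda t))\le C_0\lambda^Q\mu(B(x,t))<\infty,\qquad C_0^{-1}\lambda^a\le\frac{\phi(\lambda t)}{\phi(t)}\le C_0\lambda^b\tag{2.1}$$

for all $x\in X$, $t>0$ and $\lambda\ge1$. Put $\phi_\varepsilon(t)=t^\varepsilon\phi(t)$.

Let $\emptyset\ne\Omega\subsetneq X$ be open, $E=X\setminus\Omega$ and $\delta=\operatorname{dist}(\cdot,E)$. Fix a Borel set $Y$ with $\Omega\subset Y\subset X$, and let $\sigma$ be the restriction of $\mu$ to $Y$. The measure $\sigma$ need not be doubling. Let $\mathrm{Lip}_0(\Omega)$ consist of the Lipschitz functions on $X$ that have bounded support and vanish on $\{\delta<r\}$ for some $r>0$.

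We consider the volume condition

$$\int_{B(x,R)\cap\{\delta\ge r\}}\frac{d\mu}{\phi(\delta)}\le A\left(\frac{\sigma(B(x,\Lambda R))}{\phi(R)}+\frac{\sigma(B(x,\Lambda R)\cap\{\delta<r\})}{\phi(r)}\right)\quad(x\in E,\ 0<r\le R),\tag{V}$$

the localized inequality

$$\int_\Omega\frac{|u|^p}{\phi(\delta)}\,d\mu\le C\int_\Omega\int_{B(x,L\delta(x))}\frac{|u(x)-u(y)|^p}{\phi(\delta(x))\,\mu(B(x,\delta(x)))}\,d\sigma(y)\,d\mu(x),\tag{L}$$

and the fractional inequality

$$\int_\Omega\frac{|u|^p}{\phi(\delta)}\,d\mu\le C\,\mathcal E_p(u),\qquad\mathcal E_p(u)=\iint_{x\ne y}\frac{|u(x)-u(y)|^p\,d\sigma(y)\,d\sigma(x)}{\phi(\rho(x,y))\,\mu(B(x,\rho(x,y)))}.\tag{F}$$

For $X=\mathbb R^n$ and $Y=\Omega$, (L) is the inequality studied in [7].

**Theorem 2.1.** *The following are equivalent, with quantitative dependence of the constants.*

- (a) *(V) holds with $\Lambda=2$.*
- (b) *(V) holds with some $\Lambda\ge2$.*
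- (c) *For every $0<p<\infty$ there are $C,L\geq1$ such that (L) holds for all measurable $u$ that vanish on $E$ and make the left side finite.*
- (d) *For some $0<p<\infty$ and $C,L\ge1$, (L) holds on $\mathrm{Lip}_0(\Omega)$.*
- (e) *For some, or equivalently every, $p>b$, (F) holds on $\mathrm{Lip}_0(\Omega)$.*

*If these statements hold for $\phi$, then they hold for $\phi_\varepsilon$ whenever $|\varepsilon|$ is small. For fixed $p$ the constants are uniform in such $\varepsilon$.*

## 3. The volume condition implies the localized inequality

In this section, constants implied by $\lesssim$ and $\approx$ depend only on $C_0,Q,a,b$ and the constants in (V) or in (3.4) below. In particular they do not depend on the integer $m$ introduced later.

Put $\nu=Q+b+2$. For $k\in\mathbb Z$ define

$$w_k=\frac1{\phi(2^k)},\qquad E_k=\{\delta<2^k\},\qquad\Omega_k=E_k\setminus E_{k-1},$$

$$h_k(x,y)=(1+2^{-k}\rho(x,y))^{-\nu},\qquad V_k(x)=\int h_k(x,y)\,d\sigma(y)\in(0,\infty).$$

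The sets $\Omega_k$ partition $\Omega$. We have

$$h_k(x,y)\le3^\nu h_k(x',y)\ \text{ if }\rho(x,x')\le2^{k+1},\qquad h_k\le h_{k+i}\le2^{i\nu}h_k\ \text{ if }i\ge0.\tag{3.1}$$

Let $Z_k$ be a maximal $2^k$-separated subset of $E_k$. The balls $B(z,2^k)$, $z\in Z_k$, cover $E_k$. By (2.1), a ball of radius $\lambda2^k$ with $\lambda\ge1$ contains $\lesssim\lambda^Q$ points of $Z_k$. Moreover $1+2^{-k}\rho(z,y)\ge\max(1,2^{-k}\delta(y))$ for $z\in E_k$. Summing over dyadic annuli about $y$ therefore gives

$$\sum_{z\in Z_k}h_k(z,y)\lesssim H_k(y):=(1+2^{-k}\delta(y))^{-b-2}.\tag{3.2}$$

For $y\in\Omega$ and $|\varepsilon|\le\min(1,a/2)$ we also have

$$\sum_{k\in\mathbb Z}2^{-\varepsilon k}w_kH_k(y)\lesssim\frac1{\phi_\varepsilon(\delta(y))}.\tag{3.3}$$

Indeed, the ratio of the $k$th term to the right side is at most $C_0(\delta(y)/2^k)^{a/2}$ if $2^k\ge\delta(y)$, and at most $C_02^k/\delta(y)$ otherwise.

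For $j\ge0$ define the relative weight of the $j$th layer below scale $2^k$, and its partial sums:

$$\theta_j(x,k)=\frac{w_{k-j}}{w_kV_k(x)}\int_{E_{k-j}}h_k(x,y)\,d\sigma(y),\qquad S_j(x,k)=\sum_{i=0}^j\theta_i(x,k).$$

These functions are continuous in $x$.

**Lemma 3.1.** *If (V) holds, there is $K\ge1$ such that*

$$S_j(x,k)\le K\big(1+\theta_j(x,k)\big)\qquad(k\in\mathbb Z,\ x\in E_k,\ j\ge0).\tag{3.4}$$

*Proof.* Choose $x'\in E$ with $\rho(x,x')<2^k$, and put $B_l=B(x',2^{k+l})$ for $l\ge0$. Then

$$\sum_{l\ge0}2^{-l\nu}\mathbf 1_{B_l}\approx h_k(x,\cdot)\approx\sum_{l\ge0}2^{-l\nu}\mathbf 1_{\Lambda B_l}.$$

Let $r=2^{k-j}$ and $f=\sum_{i=0}^jw_{k-i}\mathbf 1_{E_{k-i}}$. Since $a>0$, we have $f\lesssim1/\phi(\delta)$ on $\{\delta\ge r\}$ and $f\lesssim w_{k-j}$ on $E_{k-j}$. Hence (V) and the bound $w_{k+l}\le C_0w_k$ give

$$\int_{B_l}f\,d\sigma\lesssim w_k\,\sigma(\Lambda B_l)+w_{k-j}\,\sigma(\Lambda B_l\cap E_{k-j}).$$

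Multiply by $2^{-l\nu}$, sum over $l$, and divide by $w_kV_k(x)$. ∎

The next lemma rests on the observation that once the partial sums exceed $2K$, they grow exponentially from then on.

**Lemma 3.2 (pointwise dichotomy).** *Assume (3.4). For every integer $m\ge1$ there is an integer $J\ge m$ such that, for all $k$, every $x\in E_k$ satisfies*

$$\theta_J(x,k)\ge m\qquad\text{or}\qquad S_m(x,k+i)\le2K\ \text{ for all }i=1,\dots,m.$$

*Proof.* Suppose that $S_m(x,k+i)>2K$ for some $1\le i\le m$. Abbreviate $S_j=S_j(x,k+i)$ and $\theta_j=\theta_j(x,k+i)$.

For $j\ge m$, (3.4) gives $S_j\le S_j/2+K\theta_j$, so $\theta_j\ge S_j/(2K)$. It follows that $S_{j+1}=S_j+\theta_{j+1}\ge(1+\frac1{2K})S_j$. Hence $\theta_j\ge(1+\frac1{2K})^{j-m}$ for all $j\ge m$.

By (2.1) and (3.1), for $J\ge m$,

$$\theta_J(x,k)\ge C_0^{-1}2^{-i(\nu+b)}\theta_{J+i}(x,k+i)\ge C_0^{-1}2^{-m(\nu+b)}\Big(1+\frac1{2K}\Big)^{J-m}.$$

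Choose $J$ so that the last expression is at least $m$. ∎

**Proposition 3.3.** *Assume (3.4) and let $0<p<\infty$. There are $C,L\ge1$ and $\varepsilon_0>0$ such that, whenever $|\varepsilon|\le\varepsilon_0$, inequality (L) holds with $\phi_\varepsilon$ in place of $\phi$ for all measurable $u$ that vanish on $E$ and make the left side finite.*

*Proof.* Let $m$ be an integer to be chosen. Take $J$ from Lemma 3.2, and let $|\varepsilon|\le\varepsilon_0:=\min(1/J,a/2)$.

**Step 1: the kernel.** Call $x\in\Omega_k$ *thick* if $\theta_J(x,k)\ge m$, and *thin* otherwise. Let $T_k$ be the set of thin points of $\Omega_k$. For $x\in\Omega_k$ define

$$P(x,y)=\begin{cases}\dfrac{w_{k-J}}{w_k\,\theta_J(x,k)}\,\dfrac{h_k(x,y)}{V_k(x)}\,\mathbf 1_{E_{k-J}}(y)&\text{if }x\text{ is thick},\\[3mm]\dfrac1m\displaystyle\sum_{i=1}^m\frac{h_{k+i}(x,y)}{V_{k+i}(x)}&\text{if }x\text{ is thin}.\end{cases}$$

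Then $P$ is Borel, and $\int P(x,y)\,d\sigma(y)=1$ for every $x\in\Omega$.

**Step 2: contraction.** We claim that, with $C_1$ independent of $m$ and $\varepsilon$,

$$\int_\Omega P(x,y)\,\frac{d\mu(x)}{\phi_\varepsilon(\delta(x))}\le\frac{C_1}m\,\frac1{\phi_\varepsilon(\delta(y))}\qquad(y\in\Omega).\tag{3.5}$$

Consider first the thick points. If $x\in B(z,2^k)$, then $V_k(x)\ge3^{-\nu}\sigma(B(z,2^k))$. By (3.1) and (3.2),

$$\int_{\Omega_k}\frac{h_k(x,y)}{V_k(x)}\,d\mu(x)\lesssim\sum_{z\in Z_k}h_k(z,y)\lesssim1.$$

Consequently

$$w_k\int_{\Omega_k\setminus T_k}P(x,y)\,d\mu(x)\lesssim\frac{w_{k-J}}m\mathbf 1_{E_{k-J}}(y)\lesssim\frac{w_{k-J}}mH_{k-J}(y).\tag{3.6}$$

For the thin points we group the terms by the target scale $l=k+i$. We show that

$$\frac1m\sum_{i=1}^mw_{l-i}\int_{T_{l-i}}\frac{h_l(x,y)}{V_l(x)}\,d\mu(x)\lesssim\frac{w_l}mH_l(y).\tag{3.7}$$

The sets $T_{l-1},\dots,T_{l-m}$ are covered by the balls $B(z,2^l)$, $z\in Z_l$. Suppose such a ball contains a point $x_0$ of one of these sets. Then $S_m(x_0,l)\le2K$ by Lemma 3.2. For $x$ in this ball we have $V_l(x)\approx V_l(x_0)$, $h_l(x,y)\approx h_l(z,y)$ and $h_l(x_0,x)\ge3^{-\nu}$. So the contribution of the ball to the left side of (3.7) is

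$$\lesssim\frac{h_l(z,y)}{m\,V_l(x_0)}\sum_{i=1}^mw_{l-i}\,\sigma(E_{l-i}\cap B(z,2^l))\lesssim\frac{h_l(z,y)}m\,w_lS_m(x_0,l)\lesssim\frac{w_l}m\,h_l(z,y).$$

Summing over $z$ and using (3.2) proves (3.7).

On $\Omega_k$ we have $1/\phi_\varepsilon(\delta)\approx2^{-\varepsilon k}w_k$. In both (3.6) and (3.7), the source index $k$ and the target index $l$ differ by at most $J$, so $2^{-\varepsilon k}\le2\cdot2^{-\varepsilon l}$. The left side of (3.5) is therefore $\lesssim m^{-1}\sum_l2^{-\varepsilon l}w_lH_l(y)$. Now (3.3) proves the claim.

Fix $m\ge2^{p+2}C_1$. Constants denoted $C_m$ may depend on this choice.

**Step 3: localization.** Let $x\in\Omega_k$. Since $B(x,\delta(x))\subset\Omega\subset Y$ and $\delta(x)<2^k$, we have $V_k(x)\ge2^{-\nu}\mu(B(x,\delta(x)))$. By (2.1) and (3.1), both cases in the definition of $P$ give

$$P(x,y)\le C_m\frac{(1+\rho(x,y)/\delta(x))^{-\nu}}{\mu(B(x,\delta(x)))}.\tag{3.8}$$

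Summing over annuli, the $\sigma$-integral of $P(x,\cdot)$ outside $B(x,L\delta(x))$ is at most $C_mL^{Q-\nu}$. Fix $L$ so that this is at most $1/2$.

**Step 4: absorption.** Integrate the inequality $|u(x)|^p\le2^p|u(x)-u(y)|^p+2^p|u(y)|^p$ against $P(x,y)\,d\sigma(y)$ over $B(x,L\delta(x))$. This gives

$$|u(x)|^p\le2^{p+1}\int_{B(x,L\delta(x))}P(x,y)|u(x)-u(y)|^p\,d\sigma(y)+2^{p+1}\int_\Omega P(x,y)|u(y)|^p\,d\mu(y).$$

Now integrate against $d\mu(x)/\phi_\varepsilon(\delta(x))$. By (3.8), the first term is bounded by a constant times the right side of (L). By Tonelli's theorem, (3.5) and the choice of $m$, the second term is at most $\frac12\int_\Omega|u|^p/\phi_\varepsilon(\delta)\,d\mu$. This quantity is finite, so it can be absorbed. ∎

## 4. Proof of Theorem 2.1

The implications (a)⇒(b) and (c)⇒(d) are trivial, and Section 3 proves (b)⇒(c).

**(L) implies (F) with the same $p$.** If $0<\rho(x,y)<L\delta(x)$, then (2.1) gives

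$$\phi(\rho(x,y))\,\mu(B(x,\rho(x,y)))\le C\phi(\delta(x))\,\mu(B(x,\delta(x))).$$

In particular, (c) implies (F) for every $p>b$.

**(d) implies (F) for some exponent larger than $b$.** Choose $t\ge1$ with $tp>b$. For every $\tau>0$ there is $C_\tau$ such that

$$\big||\xi|^t-|\eta|^t\big|^p\le\tau|\xi|^{tp}+C_\tau|\xi-\eta|^{tp}\qquad(\xi,\eta\in\mathbb R).$$

This follows from the mean value theorem, on distinguishing whether or not $|\xi-\eta|$ is small compared with $|\xi|$.

Apply (L) to $|u|^t\in\mathrm{Lip}_0(\Omega)$. Since $\sigma(B(x,L\delta(x)))\le C_0L^Q\mu(B(x,\delta(x)))$, the term containing $\tau$ can be absorbed when $\tau$ is small. We obtain (L), and hence (F), with exponent $tp$.

**(F) for some $p>b$ implies (a).** Suppose that $0\le v\le1$ is $(6/t)$-Lipschitz and vanishes outside a Borel set $G$. The kernel of $\mathcal E_p$ is symmetric up to a constant factor. Summing over annuli about points of $G$ gives

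$$\mathcal E_p(v)\le C\sigma(G)\sum_{j\in\mathbb Z}\frac{\min(1,2^{jp})}{\phi(2^jt)}\le C\,\frac{\sigma(G)}{\phi(t)}.\tag{4.1}$$

The series converges because $a>0$ and $p>b$.

For $x\in E$ and $0<r\le R$ put

$$\psi_{x,R}=\min\{1,(3-2\rho(x,\cdot)/R)_+\},\qquad\chi_r=\min\{1,(4\delta/r-1)_+\},\qquad u=\psi_{x,R}\,\chi_r.\tag{4.2}$$

Then $u\in\mathrm{Lip}_0(\Omega)$, and $u=1$ on $B(x,R)\cap\{\delta\ge r\}$. Write $u=\psi_{x,R}-\psi_{x,R}(1-\chi_r)$.

Apply (4.1) to the first term with $t=R$ and $G=B(x,2R)$. Apply it to the second with $t=r$ and $G=B(x,2R)\cap\{\delta<r\}$. Then (F) for $u$ gives (V) with $\Lambda=2$.

Finally, the assertion about $\phi_\varepsilon$ follows from Proposition 3.3, since the estimates above are uniform for small $|\varepsilon|$. ∎

The proof also shows that **(3.4) is equivalent to (a)–(e)**. We use this in Section 6.

## 5. Inequalities with gradients

Let $\operatorname{Lip}u(x)=\limsup_{y\to x}|u(y)-u(x)|/\rho(x,y)$. In $\mathbb R^n$ this equals $|\nabla u(x)|$ almost everywhere for Lipschitz $u$. Say that $X$ satisfies $(P_q)$ if there are $C,\lambda\ge1$ such that

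$$\int_B|u-u_B|^q\,d\mu\le Ct^q\int_{\lambda B}(\operatorname{Lip}u)^q\,d\mu$$

for all Lipschitz $u$ and all balls $B$ of radius $t$. Here $u_B$ is the mean of $u$ over $B$. This holds in $\mathbb R^n$ for every $q\ge1$. In a doubling space it follows from the usual $(1,q)$-Poincaré inequality [11].

**Theorem 5.1.** *Let $p\ge1$, $\alpha>1$ and $q=\min(p,\alpha)$. Assume that $X$ satisfies $(P_q)$, and let $\phi(t)=t^\alpha$. Then*

$$\int_\Omega|u|^p\delta^{-\alpha}\,d\mu\le C\int_\Omega(\operatorname{Lip}u)^p\,\delta^{p-\alpha}\,d\mu\qquad(u\in\mathrm{Lip}_0(\Omega))\tag{$H_{p,\alpha}$}$$

*holds if and only if (V) holds with $Y=\Omega$, and if and only if (V) holds with $Y=X$.*

*Proof.* We use the standard fact that $(H_{p_1,\alpha})$ implies $(H_{p_2,\alpha})$ when $p_2>p_1\geq1$. To see it, apply the first inequality to $|u|^{p_2/p_1}$, which gives

$$\int_\Omega|u|^{p_2}\delta^{-\alpha}\,d\mu\le C\int_\Omega|u|^{p_2-p_1}(\delta\operatorname{Lip}u)^{p_1}\delta^{-\alpha}\,d\mu,$$

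and then use Hölder's inequality.

Assume $(H_{p,\alpha})$. By this fact we may suppose $p\ge\alpha$. The function $u$ in (4.2) satisfies

$$\operatorname{Lip}u\le\frac2R\mathbf 1_{B(x,2R)}+\frac4r\mathbf 1_{B(x,2R)\cap\{\delta<r\}},$$

and $\delta\le2R$ on $B(x,2R)$. Inserting $u$ gives (V) with $Y=\Omega$. This trivially implies (V) with $Y=X$.

Now assume (V) with $Y=X$. It suffices to prove $(H_{q,\alpha})$. Apply Proposition 3.3 with exponent $q$ to $v\in\mathrm{Lip}_0(\Omega)$, taking $0\le\varepsilon\le\varepsilon_0$ such that $\eta:=\alpha+\varepsilon-q>0$.

For $z\in Z_k$ put $B_{z,k}=B(z,(L+1)2^k)$. If $x\in\Omega_k\cap B(z,2^k)$, then $B(x,L\delta(x))\subset B_{z,k}$ and $\mu(B_{z,k})\le C\mu(B(x,\delta(x)))$. For fixed $k$, the balls $\lambda B_{z,k}$ have bounded overlap and lie in $\{\delta<c2^k\}$, where $c=1+\lambda(L+1)$. Also $\operatorname{Lip}v=0$ on $E$. Hence

$$\begin{aligned}\int_\Omega|v|^q\delta^{-\alpha-\varepsilon}\,d\mu&\le C\sum_k2^{-k(\alpha+\varepsilon)}\sum_{z\in Z_k}\int_{B_{z,k}}|v-v_{B_{z,k}}|^q\,d\mu\\&\le C\sum_k2^{-k\eta}\int_{\{\delta<c2^k\}}(\operatorname{Lip}v)^q\,d\mu\\&\le\frac C{1-2^{-\eta}}\int_\Omega(\operatorname{Lip}v)^q\delta^{-\eta}\,d\mu,\end{aligned}$$

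with $C$ independent of $\varepsilon$.

If $\alpha>q$, take $\varepsilon=0$ and we are done.

If $\alpha=q$, then $q>1$ and $\eta=\varepsilon$. Take $v=u\delta^{\varepsilon/q}$, so that $\operatorname{Lip}v\le\delta^{\varepsilon/q}(\operatorname{Lip}u+\varepsilon|u|/\delta)$ on $\Omega$. We obtain

$$\int_\Omega|u|^q\delta^{-q}\,d\mu\le\frac C\varepsilon\int_\Omega(\operatorname{Lip}u)^q\,d\mu+C\varepsilon^{q-1}\int_\Omega|u|^q\delta^{-q}\,d\mu.$$

For small $\varepsilon>0$ the last term can be absorbed. ∎

## 6. Covering numbers and weak tangents

From now on $X=\mathbb R^n$ with Lebesgue measure, $\phi(t)=t^\alpha$ with $\alpha>0$, and $\gamma=n-\alpha$. Up to the value of $A$, condition $(V_\alpha)$ is (V) with $Y=\mathbb R^n$ and $\Lambda=2$.

Write $\delta_F=\operatorname{dist}(\cdot,F)$. For closed $F$, $x\in F$ and $0<t\le R$,

$$\begin{aligned}|B(x,R)\cap\{\delta_F<t\}|&\le Ct^nN(F\cap B(x,2R),t),\\t^nN(F\cap B(x,R),t)&\le C|B(x,2R)\cap\{\delta_F<t\}|.\end{aligned}\tag{6.1}$$

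The first bound is immediate. For the second, take a maximal $t/2$-separated subset of $F\cap B(x,R)$ and use the disjoint balls of radius $t/4$ about its points.

**Theorem 6.1.** *For a nonempty closed set $E\subsetneq\mathbb R^n$ the following are equivalent.*

- (i) *$(V_\alpha)$ holds.*
- (ii) *$\gamma\notin\Sigma(E)$.*
- (iii) *There are $C,\Lambda$ such that for all $x\in E$ and $0<r\le R$,*
$$\int_r^Rt^\gamma N(E\cap B(x,R),t)\,\frac{dt}t\le C\big(R^\gamma+r^\gamma N(E\cap B(x,\Lambda R),r)\big).$$

### Proof that (i)⇔(iii)

Let $B=B(x,R)$ with $x\in E$. By Fubini's theorem, the two quantities

$$\int_{B\cap\{\delta\ge r\}}\delta^{-\alpha}\,dy\qquad\text{and}\qquad\alpha\int_r^R\sigma(B\cap\{\delta<t\})\,\frac{dt}{t^{\alpha+1}}\tag{6.2}$$

differ by at most $R^{-\alpha}\sigma(B)+r^{-\alpha}\sigma(B\cap\{\delta<r\})$. So, for any $Y$, either may serve as the left side of (V). Take $Y=\mathbb R^n$, apply (6.1), and recall from Theorem 2.1 that the value of $\Lambda\ge2$ is immaterial.

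### Proof that (i)⇒(ii)

This direction adapts the argument of Koskela and Zhong [15] to weak tangents. Suppose that $F$ is a weak tangent with $\dim_HF\le\gamma$. Then $0\le\gamma<n$ and $|F|=0$. We show that $\dim_AF\ge\gamma$ is impossible.

Fix $p=\alpha+2$. By Theorem 2.1, (F) holds with $Y=\mathbb R^n$ and scale function $t^{\alpha-\varepsilon}$, uniformly for small $\varepsilon>0$. This inequality is invariant under translations and dilations.

It also passes to $\mathbb R^n\setminus F$ with the same constant. Indeed, a Lipschitz function with compact support in $\mathbb R^n\setminus F$ is admissible for all but finitely many of the approximating sets, and the distance functions converge uniformly on its support.

Fix $x\in F$ and $R,\tau>0$. Cover $F\cap\overline B(x,2R)$ by finitely many balls $B(x_i,t_i)$ with $x_i\in F$ and $\sum_it_i^{\gamma+\varepsilon}<\tau$. The function

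$$u=\big(\psi_{x,R}-\max_i\psi_{x_i,t_i}\big)_+$$

has compact support in $\mathbb R^n\setminus F$. By (4.1), its energy for the scale function $t^{\alpha-\varepsilon}$ satisfies

$$\mathcal E_p(u)\le2^p\Big(\mathcal E_p(\psi_{x,R})+\sum_i\mathcal E_p(\psi_{x_i,t_i})\Big)\le C(R^{\gamma+\varepsilon}+\tau).$$

As $\tau\to0$, $u\to\psi_{x,R}$ pointwise off $F$. Applying Fatou's lemma first as $\tau\to0$ and then as $\varepsilon\to0$, we get

$$\int_{B(x,R)}\delta_F^{-\alpha}\,dy\le CR^\gamma\qquad(x\in F,\ R>0).\tag{6.3}$$

This is Aikawa's condition, which is known to improve itself [15, 16]. Here is a direct argument. Put $M(t)=N(F\cap B(x,R),t)$. By (6.1) and (6.3),

$$t^\gamma M(t)\le CR^\gamma\quad(0<t\le R),\qquad\int_0^Rt^\gamma M(t)\,\frac{dt}t\le CR^\gamma.$$

The first bound, applied in balls of radius $2t$, gives $M(r)\le C(t/r)^\gamma M(t)$ for $r\le t\le R$. Inserting this in the second bound gives

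$$r^\gamma M(r)\log(R/r)\le CR^\gamma.$$

So, for a sufficiently large fixed $\lambda$ and every $R$, each subset of $F$ of diameter at most $R$ is covered by at most $\lambda^\gamma/2$ sets of diameter at most $R/\lambda$. If $\gamma=0$ this is absurd. If $\gamma>0$, iteration gives $\dim_AF<\gamma$.

### Proof that (ii)⇒(i)

Suppose that (i) fails. We construct a weak tangent $F$ with $\dim_HF\le\gamma\le\dim_AF$. In this part, $C$ and $c$ depend only on $n$ and $\alpha$.

Fix an integer $m\ge1$ and put $K=m2^{m(n+\alpha)}$. By the remark ending Section 4, (3.4) fails for this $K$ at some $x$, $k$ and $j=J$. Translating and dilating $E$ does not change its weak tangents, so we may assume $x=0$ and $k=0$.

Let $h(y)=(1+|y|)^{-\nu}/V_0(0)$ and $\theta_j=2^{j\alpha}\int_{E_{-j}}h\,dy$. Then

$$S:=\sum_{j=0}^J\theta_j>K(1+\theta_J),\qquad\theta_0\le1,\qquad\theta_{j+1}\le2^\alpha\theta_j.\tag{6.4}$$

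Choose a random pair $(j,y)$, with $0\le j\le J$ and $y\in E_{-j}$, according to the probability density $S^{-1}2^{j\alpha}h(y)$. Put $G=2^j(E-y)$, so that $\delta_G(0)<1$. For $i\ge1$ define

$$D_i(G)=2^{i\alpha}\int_{\{\delta_G<2^{-i}\}}e^{-|\xi|}\,d\xi,\qquad U_i(G)=\frac{2^{i\gamma}}{|B(0,2^i)\cap\{\delta_G<1\}|}.$$

A bound on $D_i$ says that $G$ is small at the fine scale $2^{-i}$. A bound on $U_i$ says that $G$ is large at the coarse scale $2^i$. We claim that

$$\mathbb E\,D_i+\mathbb E\,U_i\le C\qquad(1\le i\le m).\tag{6.5}$$

*Estimate of $D_i$.* We have $\delta_G(\xi)<2^{-i}$ if and only if $y+2^{-j}\xi\in E_{-j-i}$. Also $h(y)\le(1+|\xi|)^\nu h(y+2^{-j}\xi)$. Integrating first in $y$ and then in $\xi$, and using (6.4), we obtain

$$\mathbb E\,D_i\le\frac CS\sum_{j=0}^J\theta_{j+i}\le C\Big(1+\frac{i2^{i\alpha}\theta_J}S\Big)\le C.$$

*Estimate of $U_i$.* The set $B(0,2^i)\cap\{\delta_G<1\}$ contains a unit ball, so $U_i\le C2^{i\gamma}$. By (6.4), the event $j<i$ has probability at most $i2^{i\alpha}/K$. Its contribution to $\mathbb E\,U_i$ is thus at most $Ci2^{in}/K\le C$.

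Now let $j\ge i$ and put $t=2^{i-j}\le1$. Then

$$U_i=\frac{2^{i\gamma-jn}}{|B(y,t)\cap E_{-j}|}.$$

Tile $\mathbb R^n$ by cubes $I$ of diameter $t/2$. Since $I\subset B(y,t)$ for $y\in I$,

$$\int_{I\cap E_{-j}}\frac{h(y)\,dy}{|B(y,t)\cap E_{-j}|}\le\sup_Ih\le Ct^{-n}\int_Ih\,dy.$$

Every cube that meets $E_{-j}$ lies in $E_{i-j}$, because $2^{-j}\le t/2$. Hence the level $j$ contributes at most

$$\frac CS\,2^{j\alpha+i\gamma-jn}\,t^{-n}\int_{E_{i-j}}h\,dy=\frac CS\,\theta_{j-i}.$$

The sum over $i\le j\le J$ is at most $C$. This proves (6.5).

*Passage to the limit.* By (6.5), $\mathbb E\sum_{i=1}^mi^{-2}(D_i+U_i)\le C$. So there is a translated and dilated copy $G_m$ of $E$, containing a point $g_m\in B(0,1)$, such that

$$D_i(G_m)+U_i(G_m)\le Ci^2\qquad(1\le i\le m).$$

By the Arzelà–Ascoli theorem, along a subsequence $g_m\to g$ and $\delta_{G_m}$ converges locally uniformly. The limit is the distance function of its zero set $G_\infty$, and $F=G_\infty-g$ is a weak tangent of $E$.

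Fatou's lemma and local uniform convergence give, for every $i\ge1$,

$$\int_{\{\delta_{G_\infty}<2^{-i}\}}e^{-|\xi|}\,d\xi\le Ci^22^{-i\alpha},\qquad|B(0,2^i)\cap\{\delta_{G_\infty}<2\}|\ge c\,i^{-2}2^{i\gamma}.$$

By (6.1), for every $R\ge1$ and $i\geq1$,

$$N(F\cap B(0,R),2^{-i})\le C_R\,i^22^{i\gamma},\qquad N(F\cap B(0,2^{i+2}),2)\ge c\,i^{-2}2^{i\gamma}.$$

The first estimate forces $\gamma\ge0$ and $\dim_HF\le\gamma$. The second gives $\dim_AF\ge\gamma$. Thus $\gamma\in\Sigma(E)$. ∎

## 7. Proofs of the results in the introduction

**Theorems A and B.** In $\mathbb R^n$, $\mathrm{Lip}_0(\Omega)$ consists of the Lipschitz functions with compact support in $\Omega$. By mollification and dominated convergence, the inequalities in Theorems A and B hold on this class if and only if they hold on $C_c^\infty(\Omega)$.

Theorem A follows from Theorems 5.1 and 6.1 with $\alpha=p-\beta$.

For Theorem B, apply Theorem 2.1 with $a=b=sp<p$, taking $Y=\mathbb R^n$ or $Y=\Omega$. Together with Theorem 6.1 this gives parts 1 and 2 and the openness. Part 3 follows from Theorem 5.1 with exponent $\alpha$. ∎

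**Corollary C.** We use two known facts.

1. A Hausdorff limit of members of a semialgebraic family of uniformly bounded compact sets is semialgebraic (Bröcker [3]; see also [19]).
2. A semialgebraic set $F$ of dimension $k$ satisfies $N(F\cap B(x,R),r)\le C_F(R/r)^k$ for all $x$ and all $0<r<R$ (Yomdin and Comte [23, Chapter 5]).

Under stereographic projection, the sets $((E-x)/r)\cup\{\infty\}$, with $x\in E$ and $r>0$, form a semialgebraic family of compact subsets of the sphere. Convergence to a weak tangent $F$ becomes Hausdorff convergence to $F\cup\{\infty\}$. So $F$ is semialgebraic by fact 1.

If $F$ has dimension $k$, it contains a $k$-dimensional manifold, and fact 2 gives $\dim_HF=\dim_AF=k$. Thus $\Sigma(E)$ is the set of dimensions of the weak tangents, which is a subset of $\{0,1,\dots,n\}$. Now apply Theorems A and B. ∎

**Corollary D.** For subsets of a Euclidean space, multiplying $t$ by a fixed factor changes $N(S,t)$ by at most a constant factor. Hence condition (iii) of Theorem 6.1, for a given $\gamma$, is invariant under bi-Lipschitz maps of $E$. Apply Theorem A. ∎

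**Corollary E.** Put $\Gamma=\partial\Omega$, $\Delta=\operatorname{diam}\Omega$, $\alpha=sp$ and $\gamma=n-\alpha>0$. On $\Omega$ we have $\delta=\delta_\Gamma$. By Theorem 2.1, the regional inequality is equivalent to (V) with $Y=\Omega$.

A ball centred on $E$ that meets $\Omega$ also meets $\Gamma$. Since $\Lambda$ is free, it therefore suffices to consider centres $x\in\Gamma$.

If $t\le\Delta$, plumpness shows that each ball of radius $t/4$ centred on $\Gamma$ contains a ball of radius $\kappa t/8$ inside $\Omega$. So for such $t$, both inequalities in (6.1) hold for $F=\Gamma$ with Lebesgue measure restricted to $\Omega$. Likewise $|\Omega\cap B(x,R)|\approx R^n$ for $x\in\Gamma$ and $R\le2\Delta$.

Suppose $\Delta=\infty$. By these estimates and (6.2), (V) with $Y=\Omega$ is equivalent to condition (iii) of Theorem 6.1 for $\Gamma$. This proves the first assertion.

Suppose $\Delta<\infty$ and (V) holds. The same estimates control the part $t\le\Delta$ of the integral in (iii). The remaining part is at most $R^\gamma/\gamma$, since $N(\Gamma,t)=1$ for $t\ge\Delta$. Hence $\gamma\notin\Sigma(\Gamma)$. Letting $R\to\infty$ in (V) gives

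$$\int_{\{\delta\ge r\}}\delta^{-\alpha}\,dy\le Ar^{-\alpha}|\Omega\cap\{\delta<r\}|\le Cr^\gamma N(\Gamma,r).$$

The left side is bounded away from zero as $r\to0$, so $\dim_A\Gamma\ge\gamma$. A translate of $\Gamma$ is a weak tangent of $\Gamma$, and therefore $\dim_H\Gamma>\gamma$.

Conversely, suppose that $\Delta<\infty$, $\gamma\notin\Sigma(\Gamma)$ and $\dim_H\Gamma>\gamma$. Condition (iii) gives (V) for $R\le2\Delta$. Let $R>2\Delta$. The left side of (V) vanishes unless $r\le\Delta$, and then it equals its value for $R=2\Delta$. It is therefore at most

$$C\big(\Delta^\gamma+r^{-\alpha}|\Omega\cap\{\delta<r\}|\big).$$

Since $\dim_H\Gamma>\gamma$, the quantity $r^\gamma N(\Gamma,r)$ is bounded away from zero. Hence

$$\Delta^\gamma\le Cr^\gamma N(\Gamma,r)\le Cr^{-\alpha}|\Omega\cap\{\delta<r\}|,$$

and (V) follows. ∎
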